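\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathcal W}\newcommand{\J}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\spx}{\operatorname{sp}}
\numberwithin{equation}{section}
\title{Vacuum determinants and simplicity of\\ universal affine $W$-algebras}
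\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We decide whether the universal $W$-algebra $\W^k(\g,f)$ is simple, for every simple Lie algebra $\g$, every nilpotent element $f$, and every complex level $k$. It is simple exactly when the universal affine vertex algebra $V^k(\g)$ is simple, or when $f$ is principal and $k+h^\vee$ is a positive integer. We deduce this from a product formula for all Gram determinants of $\W^k(\g,f)$. Their degrees are computed by a degeneration to free fields, and their zeros come from the Jantzen filtration of $V^k(\g)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\g$ be a finite-dimensional complex simple Lie algebra with dual Coxeter number $h^\vee$ and lacing number $r^\vee$. For $k\in\C$ we write $\kappa=k+h^\vee$ throughout. Gorelik and Kac \cite{GK} proved that the universal affine vertex algebra $V^k(\g)$ fails to be simple if and only if
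\begin{equation}\label{eq:GK}
 r^\vee\kappa\in\Q_{\ge0}\setminus\{1/m:m\in\Z_{\ge1}\}.
\end{equation}

Quantum Hamiltonian reduction $H_f$ attaches to a nilpotent element $f\in\g$ the universal $W$-algebra $\W^k(\g,f)=H_f(V^k(\g))$ \cite{FF,KRW,KW}. This family contains the affine, Virasoro, $W_N$ and Bershadsky--Polyakov algebras. Its members are freely generated, so a basic question is at which levels they have null vectors. Gorelik and Kac answered it for $f=0$ and for minimal $f$, which includes the Virasoro algebra. For arbitrary $f$, Creutzig and Linshaw \cite[Section~3]{CL} proved simplicity at generic level, without identifying the exceptional levels.

The answer cannot be read off from the reduction of the simple quotient $L_k(\g)$. When $H_f(L_k(\g))=0$, the maximal ideal of $V^k(\g)$ reduces to all of $\W^k(\g,f)$, and this gives no information about simplicity.

\subsection{The problem and the main results}
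The first main theorem determines the exceptional levels in all cases.

\begin{theorem}\label{thm:simple}
Let $f\in\g$ be nilpotent and let $k\in\C$. Then $\W^k(\g,f)$ is simple if and only if one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $V^k(\g)$ is simple, that is, \eqref{eq:GK} fails;
\item $f$ is principal and $k+h^\vee\in\Z_{>0}$.
\end{enumerate}
\end{theorem}

In particular, $\W^k(\g,f)$ is simple at every irrational level and whenever $\kappa<0$. Moreover, all non-principal nilpotent elements have the same exceptional levels.

To state the second theorem, complete $f$ to an $\mathfrak{sl}_2$-triple $(e,2x,f)$, with $x$ dominant in a Cartan subalgebra $\h$. Let $\Phi$ be the root system, $W$ the Weyl group, $\rho$ the Weyl vector and $\ell$ the rank. Normalize the invariant form by $(\theta|\theta)=2$ for the highest root $\theta$, and put $r_\alpha=2/(\alpha|\alpha)$. For any integral weight $\lambda$, set
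\[
 \chi_\lambda=A^{-1}\sum_{\sigma\in W}\sgn(\sigma)e^{\sigma(\lambda+\rho)},\qquad
 A=\sum_{\sigma\in W}\sgn(\sigma)e^{\sigma\rho}.
\]
Thus $\chi_\lambda$ is zero or, up to sign, an irreducible character. Define
\begin{equation}\label{eq:J}
 \J_\kappa=\sum_{\substack{\alpha\in\Phi,\ m,n\in\Z_{\ge1}\\ m=\rho(\alpha^\vee)+nr_\alpha\kappa}}q^{mn}\chi_{-m\alpha}
 +\delta_{\kappa,0}\,\ell\sum_{m,n\ge1}q^{mn},\qquad J_\kappa(q)=\spx\J_\kappa ,
\end{equation}
where $\spx$ is the specialization $e^\mu\mapsto q^{-\mu(x)}$. Let $Z(q)$ be the character of $\W^k(\g,f)$, which does not depend on $k$. Let $D_n(k)\in\C[k]$ be its Gram determinant in conformal weight $n$; see Definition~\ref{def:gram}.

\begin{theorem}\label{thm:det}
Each $J_\kappa$ is a power series in $q^{1/2}$, and it vanishes unless $\kappa\in\Q_{\ge0}$. For every $n\in\frac12\Z_{\ge0}$ there is a constant $C_n\ne0$ such that
\[
 D_n(k)=C_n\prod_{\kappa_0\in\Q_{\ge0}}(k+h^\vee-\kappa_0)^{d_n(\kappa_0)},
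\]
where
\[
 \sum_nd_n(\kappa_0)q^n=\bigl(J_{\kappa_0}(q)-J_{\kappa_0}(0)\bigr)Z(q).
\]
\end{theorem}

The associated variety of $\W^k(\g,f)$ is the Slodowy slice $\mathcal S_f$. The proof also gives a geometric test for simplicity.

\begin{corollary}\label{cor:variety}
Let $k\ne-h^\vee$. Then $\W^k(\g,f)$ is simple if and only if the associated variety of its simple quotient is all of $\mathcal S_f$.
\end{corollary}

\subsection{Related work}
The starting point is a method of Sun and Yang \cite{SY}. They show that a vacuum module is simple by degenerating it to a free field algebra, keeping the bilinear form on the generators fixed, and comparing Gram determinants. They treat quadratic Lie algebras without semisimple ideals, and there the determinant is constant along the degeneration. For a simple Lie algebra it varies, but the free field limit still determines its degree, and this is the comparison we use. The limit itself is the large level limit of \cite{CL}. Matching a degree with lower bounds for orders of vanishing is the classical strategy of Jantzen \cite{Ja} and Kac--Kazhdan \cite{KK}.

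The closest earlier results are those of Gorelik and Kac \cite{GK}, whose determinant formula for $V^k(\g)$ is our main input. The minimal case, which they also studied for Lie superalgebras, rests on tools special to that orbit: the determinant formula of Kac--Wakimoto \cite{KW} and Arakawa's irreducibility theorem \cite{A1}. For principal $f$, irreducible characters are known in terms of Kazhdan--Lusztig polynomials \cite{A2,DR}, and the levels in Theorem~\ref{thm:simple}~(ii) are Feigin--Frenkel dual to levels of type (i). We know of no earlier criterion or vacuum determinant formula for arbitrary $f$.

Arakawa, Jiang and Moreau \cite{AJM} proved Corollary~\ref{cor:variety} for $f=0$. For general $f$ they proved an analogue with $H_f(L_k(\g))$ in place of the simple quotient. The Kac--Roan--Wakimoto conjecture \cite{KRW} predicts that $H_f(L_k(\g))$ is zero or simple. The sufficiency of (i) in Theorem~\ref{thm:simple} is a special case of that prediction; we prove it directly and use no case of the conjecture. Our criterion also covers the non-admissible levels at which new simple quotients are being found, such as $\kappa=4/7$ in type $D_4$ \cite{AV}.

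\subsection{Outline of the proof and organization of the paper}
Section~\ref{sec:prelim} recalls the Jantzen filtration and the reduction functor. Section~\ref{sec:free} computes $\deg D_n$ from the free field limit. Section~\ref{sec:zeros} shows that $D_n$ vanishes to order at least $d_n(\kappa_0)$ at $\kappa=\kappa_0$.

Section~\ref{sec:total} proves that these lower bounds add up to the degree, which gives Theorem~\ref{thm:det}. This is the main step. The sum over all levels cannot be rearranged freely after specialization, and a boundary term appears. We evaluate it by equivariant localization on a cotangent bundle of a partial flag variety.

It follows that $\W^k(\g,f)$ is simple exactly when $J_\kappa$ is constant. Section~\ref{sec:theta} decides this for principal and subregular $f$ by Poisson summation. The closure order on nilpotent orbits then gives Theorem~\ref{thm:simple}.

\section{Preliminaries}\label{sec:prelim}
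In this section we record the known results that we use and derive two consequences. Let $\g_j$ be the $j$-eigenspace of $\operatorname{ad}x$. Decompose $\g$ into irreducible $\mathfrak{sl}_2$-modules of dimensions $2\Delta_a-1$, where $1\le a\le N$. Then $\W^k(\g,f)$ is freely generated by fields of weights $\Delta_a\ge1$ \cite[Theorem~4.1]{KW}, so
\[
 Z(q)=\prod_{a=1}^N\ \prod_{s\in\Delta_a+\Z_{\ge0}}(1-q^s)^{-1}.
\]
We abbreviate $V=V^k(\g)$ and $\W=\W^k(\g,f)$. The same algebras over $R=\C[k]$ are denoted by $V_R$ and $\W_R$.

\subsection{The Jantzen filtration of the vacuum module}
Fix a level $k_0$ and put $z=k-k_0\in R$. Let $V_R^i$ be the set of $v\in V_R$ whose Shapovalov pairing with every vector is divisible by $z^i$. Let $V^i$ be its image in $V=V_R/zV_R$. These are graded vertex ideals. Characters of graded modules record both the degree and the $\h$-weight.

\begin{proposition}[{\cite{Ja,GK}}]\label{prop:jantzen}
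At every level, $\sum_{i\ge1}\ch V^i=\J_\kappa\,\ch V$. In particular, $\J_\kappa=0$ whenever \eqref{eq:GK} fails.
\end{proposition}

This is the vacuum determinant formula of \cite{GK}, written as a sum formula. The triple $(\alpha,m,n)$ in \eqref{eq:J} corresponds to the real root $\alpha+n\delta$, and the last term corresponds to the imaginary roots.

\subsection{Quantum Hamiltonian reduction}
Let $\mathrm{KL}_k$ be the category of graded $\widehat\g$-modules of level $k$ on which the nonnegative modes act locally finitely. For finitely generated $M\in\mathrm{KL}_k$, let $C_2(M)$ be the span of the vectors $u_{(-n)}v$ with $u\in\g$, $v\in M$, $n\ge2$. The associated variety $X_M$ is the support of the $\operatorname{Sym}\g$-module $M/C_2(M)$. It is a closed invariant cone in $\g^*\cong\g$.

\begin{proposition}[{\cite[Section~4]{A3}}]\label{prop:DS}
The following hold at every level.
\begin{enumerate}[label=(\arabic*)]
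\item For $M\in\mathrm{KL}_k$, the BRST cohomology $H_f^j(M)$ vanishes when $j\ne0$. Hence $H_f=H_f^0$ is exact.
\item If $M$ is finitely generated, then $H_f(M)$ has associated variety $X_M\cap\mathcal S_f$, and $H_f(M)\ne0$ if and only if $f\in X_M$.
\item If $M$ is the Weyl module with top of highest weight $\lambda$ in degree $d$, then $\ch H_f(M)=q^d\,(\spx\chi_\lambda)\,Z$.
\end{enumerate}
\end{proposition}

\subsection{Reductions of ideals}

\begin{lemma}\label{lem:euler}
At every level, $\sum_{i\ge1}\ch H_f(V^i)=J_\kappa Z$. In particular, $J_\kappa$ contains no negative powers of $q$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:jantzen} we may assume $\kappa\in\Q_{\ge0}$. Let $\mathcal C$ consist of the modules $M=\bigoplus_{d\ge0}M_d$ in $\mathrm{KL}_k$ with $\dim M_d<\infty$ on which the unnormalized Sugawara zero mode acts in degree $d$ by $2\kappa d$. This class contains $V$ and is closed under subquotients. The Weyl module with data $(\lambda,d)$ belongs to it exactly when
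\begin{equation}\label{eq:casimir}
 |\lambda+\rho|^2-|\rho|^2=2\kappa d .
\end{equation}
For such pairs $\lambda(x)=O(\sqrt d)$. Hence the minimum $b(L)$ of $d-\lambda(x)$ over the pairs with $d\ge L$ tends to infinity with $L$.

The lowest degree of $M\in\mathcal C$ gives a map to $M$ from a finite sum of Weyl modules in $\mathcal C$. Its kernel and cokernel begin in higher degree. Iterating, we write the class of $M$ as a finite combination of Weyl modules and of modules in $\mathcal C$ beginning in degree at least $L$. In particular, $K(M)=\ch M/\ch V$ is a series in the terms $q^d\chi_\lambda$ satisfying \eqref{eq:casimir}, and $\spx K(M)$ converges $q$-adically.

A module in $\mathcal C$ beginning in degree at least $L$ is a union of finite extensions of quotients of Weyl modules with $d\ge L$. By Proposition~\ref{prop:DS}, its reduction has weights at least $b(L)$. The expression $\ch H_f(M)-Z\spx K(M)$ is additive in $M$ and vanishes on Weyl modules. It is therefore $O(q^{b(L)})$ for every $L$, so it is zero. Apply this to $M=V^i$ and sum over $i$. The sum converges because the lowest degree of $V^i$ tends to infinity.
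\end{proof}

\begin{lemma}\label{lem:nonzero}
If $I$ is a nonzero graded ideal of $V$, then $H_f(I)\ne0$.
\end{lemma}
\begin{proof}
Let $M\subseteq I$ be the submodule generated by a nonzero vector of degree $d$. The enveloping algebra of the negative modes is a domain, and $V$ is free of rank one over it. Hence, for graded dimensions and $0<q<1$,
\[
 q^d\prod_{n\ge1}(1-q^n)^{-\dim\g}\le\ch M\le\ch\bigl(M/C_2(M)\bigr)\prod_{n\ge2}(1-q^n)^{-\dim\g}.
\]
So the Hilbert series of $M/C_2(M)$ has a pole of order $\dim\g$ at $q=1$, and $X_M=\g$. By Proposition~\ref{prop:DS}, $0\ne H_f(M)\subseteq H_f(I)$.
\end{proof}

\section{Degeneration to free fields}\label{sec:free}
We first choose generators of $\W_R$ whose operator products have controlled degree in $k$. We then rescale them so that their two-point form has a nondegenerate limit while all other terms disappear. This gives the degree of $D_n$.

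\subsection{Generators over the polynomial ring}

\begin{lemma}\label{lem:generators}
The BRST cohomology of $V_R$ is concentrated in degree zero, and $\W_R$ is freely generated over $R$ by fields $w_a$ of weights $\Delta_a$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item Suppose that $k^j\lambda^i$ times an ordered monomial in derivatives of $w_{c_1},\dots,w_{c_s}$ occurs in $[w_a{}_\lambda w_b]$. Then $j+\Delta_{c_1}+\dots+\Delta_{c_s}\le\Delta_a+\Delta_b-1$.
\item The coefficients $B_{ab}$ of $(k\lambda)^{\Delta_a+\Delta_b-1}\one$ in $[w_a{}_\lambda w_b]$ form an invertible matrix, and $B_{ab}=0$ for $\Delta_a\ne\Delta_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Section~4]{KW}, the cohomology is computed by a subcomplex $C^-$. It is freely generated by currents $J^u$ of weight $1-j$ for $u\in\g_j$ and $j\le0$, by ghosts of positive weight, and by neutral fields of weight $\frac12$. The level enters only through the terms $k\lambda(u|u')$ in the brackets of currents, and through terms $k\,\partial(\text{ghost})$ in the differential of a current.

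Filter $C^-$ by giving each generator degree equal to its weight, giving $k$ degree $1$, and giving $\partial$ and $\lambda$ degree $0$. Then the differential preserves the filtration and the bracket lowers it by at least $1$. The associated graded complex is the classical BRST complex of level $k$. Its cohomology is concentrated in degree zero and equals the classical $W$-algebra, a differential polynomial algebra over $R$ on generators of weight and degree $\Delta_a$ \cite{KW,DK2}. The standard proof works over $R$, since the first differential of its spectral sequence does not involve $k$. Lifting the classical generators gives the $w_a$ and proves (1).

We take the classical generators in the highest weight gauge, where their bracket is a Dirac bracket \cite[Section~2]{FOT}. Its constant term $\bigl(B_{ab}(k\lambda)^{\Delta_a+\Delta_b-1}\bigr)$ is a Schur complement of the bilinear form
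\[
 (u,u')\longmapsto(f|[u,u'])+k\lambda(u|u')
\]
on $\g$. Distinct $\mathfrak{sl}_2$-isotypic components are orthogonal for this form. Since $\operatorname{ad}f$ is nilpotent, the form is nondegenerate when $k\lambda\ne0$. This proves (2).
\end{proof}

Write $w_a(\zeta)=\sum_sw_{a,s}\zeta^{-s-\Delta_a}$. The ordered monomials $P=w_{a_1,-s_1}\cdots w_{a_l,-s_l}$ with $s_i\in\Delta_{a_i}+\Z_{\ge0}$, applied to $\one$, form an $R$-basis of $\W_R$. Put $P^\dagger=w_{a_l,s_l}\cdots w_{a_1,s_1}$.

\begin{definition}\label{def:gram}
For ordered monomials $P,P'$ of weight $n$, define $\Gamma_{PP'}\in R$ by $P^\dagger P'\one=\Gamma_{PP'}\one$. The \emph{Gram determinant} in weight $n$ is $D_n(k)=\det(\Gamma_{PP'})$.
\end{definition}

If the $w_a$ are quasi-primary, then $\Gamma$ is the matrix of the invariant bilinear form, up to nonzero constant factors in its rows. We shall not need this interpretation.

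\subsection{The degree of the Gram determinant}
For $s\ne0$ put $Y_s=q^s/(1-q^s)$, and let
\begin{equation}\label{eq:E}
 E(q)=\sum_{a=1}^N(2\Delta_a-1)\sum_{s\in\Delta_a+\Z_{\ge0}}Y_s .
\end{equation}

\begin{proposition}\label{prop:degree}
Every $D_n$ is nonzero, and $\sum_n(\deg D_n)\,q^n=E(q)Z(q)$.
\end{proposition}
\begin{proof}
Put $\tilde w_a=k^{1/2-\Delta_a}w_a$. By Lemma~\ref{lem:generators}~(1), a monomial with $s$ factors occurs in $[\tilde w_a{}_\lambda\tilde w_b]$ with a coefficient in $k^{-s/2}\C[k^{-1/2}]$. All products in a freely generated vertex algebra are computed from the brackets of the generators by universal formulas \cite{DK1}. So the ordered monomials in the $\tilde w_a$ span a vertex algebra over $\C[k^{-1/2}]$. Its fibre at $k^{-1/2}=0$ is the free field algebra with
\[
 [\tilde w_{a,s},\tilde w_{b,s'}]=\delta_{s+s',0}\,B_{ab}\prod_{i=1-\Delta_a}^{\Delta_a-1}(s+i).
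\]
The product is nonzero for $s\ge\Delta_a$. Hence the Gram matrix of this fibre is a direct sum of tensor products of symmetric powers of nondegenerate forms. It is therefore invertible, as in \cite[Section~4.2]{SY}.

Thus the rescaled determinant tends to a nonzero constant as $k\to\infty$. Undoing the rescaling on rows and columns, we find that $\deg D_n$ is the sum of $2\Delta_a-1$ over all factors $w_{a,-s}$ of all ordered monomials of weight $n$. The occurrences of a given $w_{a,-s}$ have generating function $Y_sZ$.
\end{proof}

\section{Zeros of the Gram determinant}\label{sec:zeros}
We now transport the Jantzen filtration to $\W_R$. Several of its terms may reduce to the whole algebra. Their number turns out to be the constant $J_\kappa(0)$ in Theorem~\ref{thm:det}.

\begin{proposition}\label{prop:lower}
Let $\kappa_0=k_0+h^\vee$. The coefficient of $q^n$ in $\bigl(J_{\kappa_0}(q)-J_{\kappa_0}(0)\bigr)Z(q)$ is nonnegative and is at most $\ord_{k_0}D_n$.
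\end{proposition}
\begin{proof}
Each $H_f(V^j)$ is an ideal of $\W$, and it equals $\W$ exactly when its weight zero space is nonzero. By Lemma~\ref{lem:euler}, this happens precisely for $j\le c$, where $c=J_{\kappa_0}(0)$. So the coefficient in question is $\sum_{j>c}\dim H_f(V^j)_n\ge0$.

Put $Q_i=V_R/V_R^i$. This module is killed by $z^i$, so it is a finite extension of objects of $\mathrm{KL}_{k_0}$. By Proposition~\ref{prop:DS}~(1), $H_f$ is exact on such extensions. Multiplication by $z$ gives exact sequences
\begin{equation}\label{eq:Q}
 0\longrightarrow Q_{i-1}\longrightarrow Q_i\longrightarrow V/V^i\longrightarrow0 .
\end{equation}
The map $\W_R\to H_f(V_R/z^iV_R)$ is onto because $H^1_f(V_R)=0$. Hence $\W_R\to H_f(Q_i)$ is onto. Its kernel $\W^i$ is stable under all modes of $\W_R$.

Let $D=\dim\W_n$. By \eqref{eq:Q}, the quotient $(\W_R/\W^i)_n$ has length
\[
 l_n=iD-\sum_{j\le i}\dim H_f(V^j)_n .
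\]
For $i\ge c$ we get $l_0=i-c$, that is, $\W^i_0=z^{i-c}R\one$. Consequently $P^\dagger v\in z^{i-c}R\one$ for all $v\in\W^i_n$ and all monomials $P$ of weight $n$. So $\Gamma$ maps a submodule of colength $l_n$ into $z^{i-c}R^D$. Taking determinants gives $\ord_{k_0}D_n+l_n\ge(i-c)D$, or
\[
 \ord_{k_0}D_n\ge\sum_{c<j\le i}\dim H_f(V^j)_n .
\]
Now let $i\to\infty$.
\end{proof}

\section{The sum over all levels and the determinant formula}\label{sec:total}
In this section we add up the bounds of Proposition~\ref{prop:lower}. Section~\ref{subsec:reflection} proves an identity for reflections, and Section~\ref{subsec:sum} uses it to evaluate the sum. Put
\[
 \Phi_0=\{\beta\in\Phi:\beta(x)=0\},\qquad \Phi_u=\{\beta\in\Phi:\beta(x)\in\Z_{>0}\},\qquad
 \pi_0=\prod_{\gamma\in\Phi_0,\ \gamma>0}\gamma .
\]
Let $W_0$ be the Weyl group of $\Phi_0$. For $j\in\frac12\Z_{>0}$, let $\nu_j=\sum_{\gamma(x)=j}\gamma$.

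\subsection{An identity for reflections}\label{subsec:reflection}

\begin{lemma}\label{lem:reflection}
For $\nu=\nu_j$, we have $\displaystyle\sum_{\beta\in\Phi_u}\nu(\beta^\vee)\,s_\beta\pi_0=2\nu(x)\,\pi_0$.
\end{lemma}
\begin{proof}
\emph{(1) A localization formula.}
Let $L$ be the connected subgroup of the adjoint group with Lie algebra $\mathfrak l=\bigoplus_{i\in\Z}\g_i$, and let $W_L$ be its Weyl group. Let $P\subseteq L$ be the parabolic subgroup with Lie algebra $\mathfrak p=\bigoplus_{i\in\Z_{\ge0}}\g_i$ and nilradical $\mathfrak u$. Consider the proper map
\[
 \mu:\mathcal Y=L\times_P\mathfrak u\longrightarrow\mathfrak l ,
\]
with $\C^*$ scaling $\mathfrak u$ and $\mathfrak l$ by the weight $-\hbar$.

Since $[\mathfrak p,e]=\mathfrak u$, the orbit $\mathcal Y^\circ$ of $[1,e]$ is open. Since $e$ is even in $\mathfrak l$, we have $\dim L\cdot e=2\dim\mathfrak u=\dim\mathcal Y$. Every point over $L\cdot e$ therefore has an open orbit and lies in $\mathcal Y^\circ$. Nilpotent orbits have even dimension, so
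\begin{equation}\label{eq:codim}
 \dim\mu(\mathcal Y\setminus\mathcal Y^\circ)\le\dim\mathcal Y-2 .
\end{equation}

The stabilizer of $[1,e]$ in $L\times\C^*$ has Lie algebra $\mathfrak l^e\oplus\C(x,1)$. The weight $\nu$ is the trace of $\g_0$ on $\g_j$, and so it defines a character of $\mathfrak p$. It vanishes on $\g^e\cap\g_0$, because $\g_j\cong\g_{-j}\cong\g_j^*$ as modules over this subalgebra. Hence $\nu-\nu(x)\hbar$ vanishes on the Lie algebra of the stabilizer.

A positive multiple of $\nu-\nu(x)\hbar$ thus defines an equivariant line bundle on $\mathcal Y$ with an invariant nowhere vanishing section on $\mathcal Y^\circ$. Its equivariant first Chern class is represented by a divisor in $\mathcal Y\setminus\mathcal Y^\circ$. By \eqref{eq:codim}, $\mu$ pushes this class forward to zero. The torus fixed points of $\mathcal Y$ are the points $[\sigma,0]$ with $\sigma\in W_L/W_0$, so the localization formula \cite{EG} gives
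\[
 \sum_{\sigma\in W_L/W_0}\sigma\left(\frac{\nu-\nu(x)\hbar}{\prod_{\beta\in\Phi_u}(-\beta)(\beta-\hbar)}\right)=0 .
\]
Write $\langle F\rangle=\sum_{\sigma\in W_L}\sigma F$. Multiply by the $W_L$-invariant polynomial $\pi_0^2\prod_{\beta\in\Phi_u}\beta^2$ and take the coefficient of $\hbar$. This yields
\begin{equation}\label{eq:loc}
 \sum_{\beta\in\Phi_u}\langle\pi_0^2\nu/\beta\rangle=\nu(x)\langle\pi_0^2\rangle .
\end{equation}

\emph{(2) Symmetrization.}
Fix $\beta\in\Phi_u$ and denote the action of $s_\beta$ by a prime. The polynomial $\eta=(\pi_0-\pi_0')/\beta$ is $s_\beta$-invariant and has degree less than $\deg\pi_0$. We have
\[
 \frac{\pi_0^2\nu-\pi_0'^2\nu'}{\beta}=\nu(\beta^\vee)\pi_0\pi_0'+\eta\,(\pi_0\nu+\pi_0'\nu').
\]
The $W_0$-antisymmetrization of $\eta$ vanishes for degree reasons, and $\nu$ is $W_0$-invariant. Hence $\langle\eta\pi_0'\nu'\rangle=\langle\eta\pi_0\nu\rangle=0$, and
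\[
 2\langle\pi_0^2\nu/\beta\rangle=\nu(\beta^\vee)\langle\pi_0\,s_\beta\pi_0\rangle .
\]
The left side of the identity in the lemma is $W_0$-antisymmetric of degree $\deg\pi_0$. So it equals $c\pi_0$ for a constant $c$. Summing over $\beta$ and using \eqref{eq:loc}, we get $c\langle\pi_0^2\rangle=2\nu(x)\langle\pi_0^2\rangle$. Finally, $\langle\pi_0^2\rangle$ is positive at regular real points.
\end{proof}

\subsection{Evaluation of the sum}\label{subsec:sum}
We write $F\equiv F'$ if $F-F'$ is independent of $q$.

\begin{proposition}\label{prop:sum}
Coefficientwise, $\sum_{\kappa\in\Q_{\ge0}}\bigl(J_\kappa(q)-J_\kappa(0)\bigr)=E(q)$.
\end{proposition}
\begin{proof}
For a large integer $K$, let $S_K=\sum_{\kappa\le K}J_\kappa$. Negative $\kappa$ contribute zero by Proposition~\ref{prop:jantzen}, so we may include them. By \eqref{eq:J},
\[
 S_K=\ell\sum_{n\ge1}Y_n+\sum_{n\ge1}S_{n,K},\qquad
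 S_{n,K}=\sum_{\alpha\in\Phi}\ \sum_{m=1}^{\rho(\alpha^\vee)+nr_\alpha K}q^{mn}\spx\chi_{-m\alpha}.
\]
The term indexed by $(\alpha,m,n)$ has $q$-adic order at least $m(n-\theta(x))$, so these sums converge. We compute the limit of $S_K$ modulo constants in four steps.

\smallskip\noindent\emph{(1) Large $n$.}
Since $\sum_\beta e^{-m\beta}$ is $W$-invariant, it equals $\sum_\alpha\chi_{-m\alpha}$. By the bound just given, as $K\to\infty$,
\[
 \sum_{n>\theta(x)}S_{n,K}\longrightarrow\sum_{n>\theta(x)}\ \sum_{\beta\in\Phi}Y_{n+\beta(x)} .
\]

\noindent\emph{(2) A closed form for $n\le\theta(x)$.}
Put $q=e^{-t}$, fix a regular $v\in\h$, and evaluate characters at $y=tx+\varepsilon v$. The specialization $\spx$ is the value at $\varepsilon=0$. Insert the definition of $\chi_{-m\alpha}$, put $\beta=\sigma\alpha$, and sum the geometric series in $m$. We find that $S_{n,K}$ is the coefficient of $\varepsilon^0$ in
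\begin{equation}\label{eq:closed}
 \sum_{\beta\in\Phi}\frac1{e^{\delta}-1}\left(1-e^{-nr_\beta K\delta}\,\frac{A(y-\delta\beta^\vee)}{A(y)}\right),
 \qquad \delta=nt+\beta(y).
\end{equation}
If $n+\beta(x)\ne0$, the term indexed by $\beta$ contributes
\[
 Y_{n+\beta(x)}+q^{cK}R(K),\qquad c=nr_\beta(n+\beta(x))\ne0 .
\]
Here $R$ is a polynomial in $K$ whose coefficients are rational functions of a root of $q$.

\smallskip\noindent\emph{(3) The terms with $n+\beta(x)=0$.}
These are indexed by $\beta\in-\Phi_u$. For them $\delta=\varepsilon\beta(v)$ and $y-\delta\beta^\vee=tx+\varepsilon s_\beta v$. The Weyl denominator formula gives
\[
 A(tx+\varepsilon v)=C(t)\,\varepsilon^{\deg\pi_0}\pi_0(v)\bigl(1+\varepsilon G(v)+O(\varepsilon^2)\bigr),
 \qquad G=\sum_{j>0}\bigl(\tfrac12+Y_j\bigr)\nu_j ,
\]
with $C(t)\ne0$ independent of $v$. Therefore
\[
 \frac{A(y-\delta\beta^\vee)}{A(y)}=\frac{\pi_0(s_\beta v)}{\pi_0(v)}\bigl(1-\delta\,G(\beta^\vee)+O(\varepsilon^2)\bigr).
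\]
Up to terms independent of $q$, the contribution of $\beta$ to \eqref{eq:closed} is thus $G(\beta^\vee)\pi_0(s_\beta v)/\pi_0(v)$. By Lemma~\ref{lem:reflection}, the sum of these contributions over $\beta\in-\Phi_u$ is
\[
 -2G(x)\equiv-2\sum_{j>0}j\,(\dim\g_j)\,Y_j .
\]

\noindent\emph{(4) The limit.}
Collecting terms, we obtain $S_K\equiv U+\sum_{c\ne0}q^{cK}R_c(K)+o(1)$. The sum over $c$ is finite, $o(1)$ tends to zero $q$-adically, and
\[
 U=\sum_{\substack{n\ge1,\ j\in\frac12\Z\\ n+j\ne0}}(\dim\g_j)Y_{n+j}-2\sum_{j>0}j\,(\dim\g_j)Y_j .
\]
By Lemma~\ref{lem:euler}, $S_K$ has no negative powers of $q$. This forces $R_c=0$ for $c<0$: otherwise the smallest such $c$ would give an uncancelled negative power for large $K$. The terms with $c>0$ tend to zero. So $S_K$ tends to $U$ modulo constants.

Since $Y_{-s}=-1-Y_s$, we may write $U$, modulo constants, as a combination of the $Y_s$ with $s>0$. The coefficient of $Y_s$ is
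\[
 \dim\g_{-s}+\dim\g_{-s+1}+\dots+\dim\g_{s-1}-2s\dim\g_s .
\]
Consider an irreducible $\mathfrak{sl}_2$-summand of dimension $2\Delta-1$. It contributes nothing unless $s-\Delta\in\Z$. If $s<\Delta$, it contributes $2s-2s=0$. If $s\ge\Delta$, it contributes $2\Delta-1$. Hence $U\equiv E$. Both sides of the proposition have zero constant term, so they are equal.
\end{proof}

\subsection{Proof of the determinant formula}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The first sentence follows from Proposition~\ref{prop:jantzen} and Lemma~\ref{lem:euler}. By Proposition~\ref{prop:lower}, $0\le d_n(\kappa_0)\le\ord_{k_0}D_n$ for every $k_0$. By Propositions~\ref{prop:sum} and~\ref{prop:degree}, $\sum_{\kappa_0}d_n(\kappa_0)=\deg D_n$. So all the upper bounds are equalities, and $D_n$ has no further zeros.
\end{proof}

\begin{corollary}\label{cor:constant}
The following are equivalent:
\begin{enumerate}[label=(\roman*)]
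\item $\W^k(\g,f)$ is not simple;
\item $J_\kappa$ is not constant;
\item $V^k(\g)$ has a nonzero graded ideal $I$ with $f\in X_{V/I}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Suppose that $J_\kappa$ is constant. At the critical level, $\chi_{-\rho(\alpha^\vee)\alpha}=-1$ for $\alpha>0$, and so
\[
 J_0=\ell\sum_{m\ge1}Y_m-\sum_{\alpha>0}Y_{\rho(\alpha^\vee)} ,
\]
which is not constant. Thus $\kappa\ne0$, so $\W$ has a conformal vector and its ideals are graded. By Theorem~\ref{thm:det}, $D_n(k)\ne0$ for all $n$. Every nonzero homogeneous vector is then sent by some $P^\dagger$ to a nonzero multiple of $\one$, and $\W$ is simple. This proves (i)$\Rightarrow$(ii).

If (ii) holds, then by Lemma~\ref{lem:euler} some $H_f(V^i)$ is neither $0$ nor $\W$. Proposition~\ref{prop:DS} gives (iii) with $I=V^i$. If (iii) holds, then $H_f(I)$ is a proper ideal by Proposition~\ref{prop:DS}, and it is nonzero by Lemma~\ref{lem:nonzero}.
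\end{proof}

\begin{example}
For the Virasoro algebra, the only series $J_\kappa$ with a nonzero coefficient of $q^2$ are $J_0$, $J_{3/2}$ and $J_{2/3}$, and each begins with $q^2$. Thus $D_2$ is proportional to $\kappa(2\kappa-3)(3\kappa-2)=-\kappa^2c$, where $c=13-6\kappa-6/\kappa$. This is the expected value, since the generator over $R$ is $\kappa$ times the conformal vector.
\end{example}

\section{Theta series and the classification of simple levels}\label{sec:theta}
It remains to decide when $J_\kappa$ is constant. By Corollary~\ref{cor:constant}~(iii), non-simplicity for $f$ implies non-simplicity for every element in the closure of its orbit. We shall therefore need only the principal and subregular cases.

In Sections~\ref{subsec:poisson} and~\ref{subsec:two}, let $\kappa\in\Q_{>0}$. Write $\kappa_\beta=r_\beta\kappa=p_\beta/p'_\beta$ in lowest terms. These numbers depend only on the length of $\beta$.

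\subsection{Poisson summation}\label{subsec:poisson}
For real $\xi\in\h$, $\beta\in\Phi$ and $\sigma\in W$, put
\[
 a=(\sigma\rho)(\beta^\vee)\in\Z\setminus\{0\},\qquad b=\beta(\xi),\qquad
 \psi=(\sigma\rho)(\xi)+\frac{(a-\kappa_\beta b)^2}{4\kappa_\beta}.
\]
Replacing $\sigma$ by $s_\beta\sigma$ changes the sign of $a$ and leaves $\psi$ unchanged. For the set $\Psi$ of all roots of a given length, with common values $p=p_\beta$ and $p'=p'_\beta$, define
\[
 F_{\Psi,s}(t,\xi)=\sum_{\beta\in\Psi}\sum_{\sigma\in W}\sgn(\sigma)\sin\frac{\pi sa}{p}\,\sin\frac{\pi sb}{p'}\;e^{t\psi}.
\]

\begin{lemma}\label{lem:poisson}
There is a constant $C$ such that, with $q=e^{-t}$, $t>0$, and characters evaluated at $t\xi$,
\begin{equation}\label{eq:poisson}
 A(t\xi)\,(\J_\kappa-C)=-\sum_\Psi\sqrt{\frac{\pi}{tpp'}}\ \sum_{s\ge1}e^{-\pi^2s^2/(tpp')}F_{\Psi,s}(t,\xi).
\end{equation}
\end{lemma}
\begin{proof}
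In \eqref{eq:J}, $m$ is an integer exactly when $n\in p'_\alpha\Z$. We first drop the condition $m\ge1$. The finitely many terms with $m=0$ are constants. The terms with $m<0$ add up to $\J_{-\kappa}$ with $q$ replaced by $q^{-1}$, which is zero by Proposition~\ref{prop:jantzen}.

The summand is invariant under $(\alpha,m,n)\mapsto(-\alpha,-m,-n)$, and it equals $-1$ when $n=0$. Putting $\beta=\sigma\alpha$ and completing the square, we obtain
\[
 A(t\xi)(\J_\kappa-C)=\frac12\sum_{\beta,\sigma}\sgn(\sigma)\,e^{t\psi}\sum_{j\in\Z}
 \exp\Bigl(-tp_\beta p'_\beta\Bigl(j+\frac a{2p_\beta}+\frac b{2p'_\beta}\Bigr)^2\Bigr).
\]
By Poisson summation, the inner sum is
\[
 \sqrt{\frac{\pi}{tpp'}}\ \sum_{s\in\Z}e^{-\pi^2s^2/(tpp')}\cos\Bigl(\frac{\pi sa}p+\frac{\pi sb}{p'}\Bigr).
\]
Pairing $\sigma$ with $s_\beta\sigma$ removes the product of cosines in the addition formula and leaves \eqref{eq:poisson}.
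\end{proof}

\begin{lemma}\label{lem:test}
Suppose that one of the following holds for some $\Psi$.
\begin{enumerate}[label=(\alph*)]
\item $x$ is regular, and $F_{\Psi,1}(t,x)$ is not identically zero in $t$.
\item $\kappa\in\Z$, all roots take integer values on $x$, $\Phi_0=\{\pm\alpha\}$, and the derivative of $F_{\Psi,1}(t,\xi)$ at $\xi=x$ in the direction $\alpha^\vee$ is not identically zero in $t$.
\end{enumerate}
Then $J_\kappa$ is not constant.
\end{lemma}
\begin{proof}
Evaluate \eqref{eq:poisson} at $\xi=x$ in case (a), and differentiate it there in case (b). In both cases we get
\[
 A^*(t)\,(J_\kappa-C)=t^{-1/2}\sum_{\Psi,s}e^{-\pi^2s^2/(tpp')}F^*_{\Psi,s}(t).
\]
Here $A^*$ is a nonzero entire function. The $F^*_{\Psi,s}$ are exponential polynomials with exponents in a fixed finite set and with coefficients $O(s)$, and they are not all zero.

The values of $pp'$ for long and short roots differ by the factor $r^\vee\in\{2,3\}$, which is not a square. So the numbers $s^2/(pp')$ are pairwise distinct. A nonzero exponential polynomial vanishes to finite order at $t=0$. Hence the nonzero term with the least $s^2/(pp')$ dominates as $t\to0$. It follows that $J_\kappa-C$ tends to zero but is not identically zero.
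\end{proof}

\subsection{Principal and subregular elements}\label{subsec:two}
To show that an exponential polynomial is nonzero, we find its smallest exponent. In each pair $\{\sigma,s_\beta\sigma\}$, choose $\sigma$ with $ab\le0$. At $\xi=x$ we then have
\begin{equation}\label{eq:psi}
 \psi=(\sigma\rho)(x)+\frac{(|a|+\kappa_\beta|b|)^2}{4\kappa_\beta},\qquad (\sigma\rho)(x)\ge-\rho(x).
\end{equation}
The last inequality is an equality exactly when $\sigma\in W_0\sigma_0$, where $\sigma_0$ is the longest element of $W$. Note also that each summand of $F_{\Psi,s}$ is unchanged by $\beta\mapsto-\beta$ and by $\sigma\mapsto s_\beta\sigma$.

\begin{proposition}\label{prop:principal}
Let $f$ be principal. Then $J_\kappa$ is constant if and only if $p_\beta=1$ or $p'_\beta=1$ for each root $\beta$.
\end{proposition}
\begin{proof}
Here $x=\rho^\vee$ is regular, and $a$ and $b$ are nonzero integers. If the condition holds, every $F_{\Psi,s}(t,x)$ vanishes, and $J_\kappa=C$ by \eqref{eq:poisson}.

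Suppose that $p,p'\ge2$ for some $\Psi$. By \eqref{eq:psi}, the smallest exponent in $F_{\Psi,1}$ occurs for $\sigma=\sigma_0$ and $|a|=|b|=1$, that is, for $\pm\beta$ simple. All these terms have the same coefficient
\[
 -\sgn(\sigma_0)\sin(\pi/p)\sin(\pi/p')\ne0 .
\]
Now apply Lemma~\ref{lem:test}~(a).
\end{proof}

\begin{proposition}\label{prop:subregular}
Let $f$ be subregular, and let $\kappa\in\Z_{>0}$ with $r^\vee\kappa\ge2$. Then $J_\kappa$ is not constant.
\end{proposition}
\begin{proof}
Let $\Psi$ be the set of short roots, with all roots counted as short in the simply laced case. Then $p=r^\vee\kappa\ge2$ and $p'=1$. We use the weighted Dynkin diagram of the subregular orbit \cite{CM}. In type $A_{2m}$, the two middle simple roots take the value $\frac12$ on $x$, and the others take the value $1$. In every other type, one short simple root $\alpha$ takes the value $0$, and the others take the value $1$.

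In type $A_{2m}$, the element $x$ is regular and $|b|\ge\frac12$. By \eqref{eq:psi}, the smallest exponent in $F_{\Psi,1}$ occurs for $\sigma=\sigma_0$ and $\pm\beta$ a middle simple root. These terms have the same coefficient $-\sgn(\sigma_0)\sin(\pi/p)\ne0$. So Lemma~\ref{lem:test}~(a) applies.

In the other types $b\in\Z$, so the derivative in Lemma~\ref{lem:test}~(b) is
\[
 \pi\sum_{\beta\in\Psi}\sum_{\sigma\in W}\sgn(\sigma)\sin\frac{\pi a}p\,(-1)^b\,\beta(\alpha^\vee)\,e^{t\psi}.
\]
By \eqref{eq:psi}, the smallest exponent occurs for $b=0$, $|a|=1$ and $\sigma\in W_0\sigma_0$. These are the four terms with $\beta=\pm\alpha$ and $\sigma\in\{\sigma_0,s_\alpha\sigma_0\}$. Each has coefficient $-2\pi\sgn(\sigma_0)\sin(\pi/p)\ne0$. So Lemma~\ref{lem:test}~(b) applies.
\end{proof}

\subsection{Proof of the simplicity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
If (i) holds, then $J_\kappa=0$ by Proposition~\ref{prop:jantzen}. If (ii) holds, then $p'_\beta=1$ for all $\beta$, and $J_\kappa$ is constant by Proposition~\ref{prop:principal}. In both cases $\W$ is simple by Corollary~\ref{cor:constant}.

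Conversely, assume that \eqref{eq:GK} holds and (ii) fails. If $\kappa=0$, then $J_0$ is not constant, as we saw in the proof of Corollary~\ref{cor:constant}. Two cases remain.

Suppose that $\kappa=p/p'>0$ in lowest terms with $p'\ge2$. If $p\ge2$, the long roots have $p_\beta,p'_\beta\ge2$. If $p=1$, then \eqref{eq:GK} gives $r^\vee\ge2$ and $r^\vee\nmid p'$, so the short roots have $(p_\beta,p'_\beta)=(r^\vee,p')$. By Proposition~\ref{prop:principal} and Corollary~\ref{cor:constant}, there is a nonzero graded ideal $I$ such that $X_{V/I}$ contains a principal nilpotent element. Being closed and invariant, $X_{V/I}$ contains the whole nilpotent cone, and hence $f$.

Suppose that $\kappa\in\Z_{>0}$. Then $r^\vee\kappa\ge2$ by \eqref{eq:GK}, and $f$ is not principal. By Proposition~\ref{prop:subregular} and Corollary~\ref{cor:constant}, there is a nonzero graded ideal $I$ such that $X_{V/I}$ contains a subregular element. The closure of the subregular orbit contains every non-principal nilpotent element \cite{CM}, so again $f\in X_{V/I}$.

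In both cases Corollary~\ref{cor:constant} shows that $\W$ is not simple.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:variety}]
If $\W$ is simple, its associated variety is $\mathcal S_f$. Otherwise take $I$ as in Corollary~\ref{cor:constant}~(iii). The simple quotient of $\W$ is a quotient of $H_f(V/I)\ne0$, so its associated variety lies in $X_{V/I}\cap\mathcal S_f$.

The ideal $I$ contains a nonzero singular vector. At a noncritical level, every such vector has nonzero image in $V/C_2(V)$ \cite[Section~3]{AJM}. Hence $X_{V/I}$ is a proper closed invariant subset of $\g$. The adjoint orbits meeting $\mathcal S_f$ form a dense subset of $\g$, so $X_{V/I}$ does not contain $\mathcal S_f$.
\end{proof}

\begin{remark}
The proof uses that $\g$ is a simple Lie algebra, both in Proposition~\ref{prop:DS} and in the Weyl group computations. We make no claim about Lie superalgebras. Theorem~\ref{thm:det} locates the first weight in which a Gram determinant vanishes at a given level, but it does not provide generators of the maximal ideal.
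\end{remark}

\end{document}
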